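\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\CP}{{\mathbb C}{\rm P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\td}{\mathop{\rm td}\nolimits}
\newcommand{\pmin}{p_{\min}}
\newcommand{\pmax}{p_{\max}}

\title{On the Kobayashi--Ochiai theorem for Hamiltonian circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Fano $n$-fold whose first Chern class is divisible by $n+1$ or by $n$ is a projective space or a quadric. The analogue of this theorem for Hamiltonian circle actions with isolated fixed points has been known only under additional assumptions, such as unimodality of the Betti numbers or vanishing of an elliptic genus.

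We remove these assumptions in all dimensions. A manifold of index $n+1$ is homotopy equivalent to $\CP^n$ and has its Chern classes. A monotone manifold of index $n\ge3$ has the integral cohomology ring and the Chern classes of the quadric. In both cases the weights are those of a linear action.
\end{abstract}

\section{Introduction}

Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n$ with an effective Hamiltonian action of ${\bf S}^1$ whose fixed points are isolated. The {\it index} of $X$ is the largest integer $N$ such that $c_1(X)=Nh$ with $h\in H^2(X;\Z)$. The manifold is {\it monotone} if $[\omega]$ is a positive multiple of $c_1(X)$.

Denote the weights at a fixed point $p$ by $w_{p1},\ldots,w_{pn}$. The generalized Todd genus is rigid \cite{AH,Kr1}, that is, the sum
$$
\sum_p\prod_{j=1}^n\frac{xz^{w_{pj}}+y}{z^{w_{pj}}-1} \eqno (1.1)
$$
does not depend on $z$. Musin \cite{Mus} treated the constancy of such a sum as a functional equation. He showed that the linear actions on $\CP^2$ alone force a rigid genus to be a generalized Todd genus. We read the same equation in the other direction. The genus is given, and we solve for the weights of an unknown action.

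Kobayashi and Ochiai \cite{KO} proved that a Fano manifold has index at most $n+1$, that the only one of index $n+1$ is $\CP^n$, and that the only one of index $n$ is the quadric $Q_n$. Sabatini \cite{Sab}, building on work of Hattori \cite{Hat}, proved that $N\le n+1$ in our setting too. The symplectic Kobayashi--Ochiai problem concerns the two largest values (see \cite{Sab,GHS,Cha,BCSS}). If $N=n+1$, is $X$ homotopy equivalent and complex cobordant to $\CP^n$? If $X$ is monotone and $N=n$, does it have the cohomology of $Q_n$?

The answers are known when the number of fixed points is the expected one. See Hattori \cite{Hat}, Tolman \cite{Tol} and Li \cite{Li1} for $n+1$ fixed points, and Li \cite{Li2} for $n+2$. So the difficulty is to bound this number. Godinho, von Heymann and Sabatini \cite{GHS} and Charton \cite{Cha} did so for actions that have a toric one-skeleton and unimodal even Betti numbers. Unimodality is itself an open question; see \cite{Cho} for recent progress. Bringmann, Caviedes Castro, Sabatini and Schwagenscheidt \cite{BCSS} settled the case $N=n+1$ when the elliptic genus of level $n+1$ vanishes.

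There are related results in Hamiltonian dynamics. \c{C}ineli, Ginzburg and G\"urel \cite{CGG} detect quantum products from the eigenvalues of a pseudo-rotation, and Banik \cite{Ban} characterized the quantum homology of $\CP^n$ for toric pseudo-rotations. These results need conditions on the eigenvalues.

In this paper we answer both questions affirmatively, with no further assumptions (Theorems 4.1 and 5.1). We do not determine the diffeomorphism or symplectomorphism type of $X$. Rigidity, applied to the isotropy submanifolds, gives a conservation law for the weights (Section 2). For $N=n+1$ it produces an invariant sphere near which the action is a linear action on $\CP^n$, and for $N=n$ there is a similar sphere (Section 3). This sphere determines one quantum product, and that product bounds all the Betti numbers. The weights can then be recovered (Sections 4 and 5).

\section{Circle actions and rigid sums}

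\subsection{Weights and the moment map}

We take ${\bf S}^1={\mathbb R}/\Z$, so that the moment map near a fixed point is
$$H=H(p)+\pi\sum_j w_{pj}|z_j|^2.$$
Let $\lambda_p$ be the number of negative weights at $p$, and let $u$ be the generator of $H^2(B{\bf S}^1)$. We use the following standard facts \cite{Kir,Tol}.

\begin{itemize}
\item[(M1)] $X$ is simply connected, $H^*(X;\Z)$ is free and lies in even degrees, and $b_{2j}=\#\{p:\lambda_p=j\}\ge1$ for $0\le j\le n$. In particular, $H$ has one minimum $\pmin$ and one maximum $\pmax$.
\item[(M2)] $H^*_{S^1}(X;\Z)$ is a free $\Z[u]$-module whose quotient by $u$ is $H^*(X;\Z)$. An equivariant class is determined by its restrictions to the fixed points.
\item[(M3)] A homogeneous equivariant class that is nonzero at $p$ and vanishes at all fixed points with $H<H(p)$ has degree at least $2\lambda_p$. There is a class of degree $2\lambda_p$ that is nonzero at $p$ and vanishes at all other fixed points with $H\le H(p)$.
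\end{itemize}

\noindent They also hold for the reversed action and for each component of the fixed set $X^{\Z_k}$ of a finite subgroup. We normalize $H(\pmin)=0$.

Fix an invariant compatible almost complex structure. The orbits through a nonconstant gradient line of $H$, together with its ends $p$ (lower) and $p'$ (upper), form a holomorphic sphere $S$. Every invariant simple holomorphic sphere arises in this way \cite{MT}. The {\it weight} $w$ of $S$ is the order of its generic stabilizer. It divides a weight at $p$ and a weight at $p'$.

A class $D\in H^2(X;\Z)$ has a unique equivariant extension that vanishes at $\pmin$. Write its restriction to $p$ as $-D(p)u$. Then
$$
D\cdot S=\frac{D(p')-D(p)}{w},\qquad \omega(S)=\frac{H(p')-H(p)}{w}. \eqno (2.1)
$$
Put $a_p=h(p)$ and $\sigma_p=\sum_j w_{pj}$. Since $c_1=Nh$, we have
$$
\sigma_p=\sigma_{\pmin}-Na_p. \eqno (2.2)
$$
(The class $c_1$ is nonzero, because $\sigma_{\pmin}>0>\sigma_{\pmax}$.) If $p$ and $p'$ lie in one component of $X^{\Z_k}$, then their weights agree modulo $k$, and $a_p\equiv a_{p'}\pmod k$.

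\subsection{Twisted Todd sums}

By the index theorem,
$$
\chi_k(z):=\sum_p\frac{z^{-ka_p}}{\prod_j(1-z^{w_{pj}})}
$$
is a Laurent polynomial, and $\chi_k(1)=\int e^{-kh}\td(X)$. The next statement is known \cite{Kr2,Hat,Sab}.

\begin{prop}
We have $\chi_0=1$, and $\chi_k=0$ for $0<k<N$. Moreover, $\int h^n=1$ if $N=n+1$, and $\int h^n=2$ if $N=n$.
\end{prop}

\begin{proof}
For $z>0$, formula $(2.2)$ gives
$$
z^{k\sigma_{\pmin}/N}\chi_k(z)=\sum_p\prod_j\frac{z^{kw_{pj}/N}}{1-z^{w_{pj}}}.
$$
The left side is a finite sum of powers of $z$. For $0\le k\le N$ the right side has finite limits at $0$ and $\infty$, so it is constant. Its limit at $0$ is $1$ for $k=0$, is $0$ for $0<k<N$, and is $(-1)^n$ for $k=N$. It remains to use
$$
\int h^n=\int(1-e^{-h})^n\td(X)=\sum_{k=0}^n(-1)^k\binom nk\chi_k(1).
$$
\end{proof}

\subsection{Rigidity at roots of unity}

\begin{defn}
For $t>0$, the level of a fixed point $p$ is
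$$\ell_p(t):=\sum_j\lfloor tw_{pj}\rfloor.$$
We call $t$ regular if none of the numbers $tw_{pj}$, for any $p$, is an integer.
\end{defn}

For small $t$ we have $\ell_p(t)=-\lambda_p$. Now let $t_0=r/k$ be in lowest terms, and let $Y$ be a component of $X^{\Z_k}$. For a fixed point $p\in Y$, denote by $s^+(p)$ and $s^-(p)$ the numbers of positive and negative weights of $T_pY$. These are exactly the weights divisible by $k$. Hence
$$
\ell_p(t_0-0)=\ell_p(t_0)-s^+(p),\qquad \ell_p(t_0+0)=\ell_p(t_0)-s^-(p). \eqno (2.3)
$$
The sum of the fractional parts of the $t_0w_{pj}$ is the same for all $p\in Y$. So by $(2.2)$,
$$
\ell_p(t_0)-\ell_{p'}(t_0)=Nt_0(a_{p'}-a_p)\in N\Z\quad\mbox{ for } p,p'\in Y. \eqno (2.4)
$$

The following conservation law is the combinatorial part of the rigidity of elliptic genera of level $N$ \cite{BT,Hir}.

\begin{prop}
For each residue $j$ modulo $N$, the number of fixed points with $\ell_p(t)\equiv j\pmod N$ is the same for all regular $t$.
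\end{prop}

\begin{proof}
It suffices to compare $t_0-0$ with $t_0+0$ on each component $Y$. Apply the rigidity of $(1.1)$ to $Y$. The limits $z\to\infty$ and $z\to0$ give
$$
\sum_{p\in Y}x^{s^+(p)}(-y)^{s^-(p)}=\sum_{p\in Y}x^{s^-(p)}(-y)^{s^+(p)}.
$$
Thus $s^+$ and $s^-$ take each value equally often on $Y$. By $(2.4)$, $\ell_p(t_0)$ is constant modulo $N$ on $Y$. The claim now follows from $(2.3)$.
\end{proof}

\section{Invariant lines}

\begin{prop}
Suppose that $N\ge n+1$. Then $N=n+1$, and for some $W$ a component $Y$ of $X^{\Z_W}$ is a two-sphere through $\pmin$ and $\pmax$. The weights at these two points are
$$
(w_1,\ldots,w_{n-1},W)\quad\mbox{and}\quad(w_1-W,\ldots,w_{n-1}-W,-W),
$$
where $0<w_j<W$. Moreover, $h\cdot Y=1$.
\end{prop}

\begin{proof}
Let $W$ be the largest absolute value of a weight at $\pmin$ or $\pmax$. The statement is unchanged when the action is reversed, so we may assume that $W$ occurs at $\pmin$, with multiplicity $m\ge1$.

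For small $t$, the condition $\ell_p(t)\equiv1\pmod N$ means that $\lambda_p=N-1$. If $N>n+1$, then by Proposition 2.2 no point has level $1$ modulo $N$ at any regular $t$. If $N=n+1$, then exactly one point does. For $t<1/W$ this point is $\pmax$, since $\ell_{\pmax}(t)=-n$.

Let $t_0=1/W$, and let $Y$ be the component of $X^{\Z_W}$ through $\pmin$. Then $\dim Y=2m$ and $\ell_{\pmin}(t_0)=m$. By (M1) there is a point $q\in Y$ with $s^-(q)=1$. Formulas $(2.3)$ and $(2.4)$ give
$$
\ell_q(t_0-0)\equiv m-(m-1)=1\pmod N.
$$
Therefore $N=n+1$ and $q=\pmax$. All weights at $\pmax$ are negative, so $m=1$ and $Y$ is a sphere. The normal weights at $\pmax$ lie in $[-W,0)$ and agree modulo $W$ with those at $\pmin$. This determines them. Finally, $c_1\cdot Y=(\sigma_{\pmin}-\sigma_{\pmax})/W=n+1$.
\end{proof}

In the monotone case it is enough to look at the first jump of the levels. This is the largest-weight argument used in \cite{Tol,JT,Li1}.

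\begin{prop}
Suppose that $N=n\ge3$ and $[\omega]=h$. Let $W$ be the largest absolute value of a weight on $X$. After possibly reversing the action, the component $Y$ of $X^{\Z_W}$ through $\pmin$ is a two-sphere. Its other fixed point $q$ has $a_q=W$ and $\lambda_q=n-1$. The weights at $\pmin$ and $q$ are
$$
(\kappa,w_2,\ldots,w_{n-1},W)\quad\mbox{and}\quad(\kappa,w_2-W,\ldots,w_{n-1}-W,-W),
$$
where $0<\kappa,w_j<W$.
\end{prop}

\begin{proof}
Here $H(p)=a_p$. Let $Y$ be a component of $X^{\Z_W}$ of dimension $2m>0$, and let $p$ be its minimum. For $p'\in Y$ we have $\ell_{p'}(1/W)=s^+(p')-\lambda_{p'}$. So $(2.4)$ becomes
$$
\lambda_{p'}-\lambda_p+s^-(p')=n\,d(p'),\qquad d(p'):=(a_{p'}-a_p)/W\in\Z.
$$
Choose $q\in Y$ with $s^-(q)=1$. Then $d(q)\ge1$ and the left side is at most $n+1$. Hence $d(q)=1$ and $\lambda_q-\lambda_p=n-1$.

If $m\ge2$, then the maximum of $Y$ has $d\ge2$, which forces $m=n$. Then $Y=X$ and $n-1=\lambda_q=1$, a contradiction. Thus $Y$ is a sphere. After possibly reversing the action, $\lambda_p=0$ and $\lambda_q=n-1$. Each normal weight $w$ at $p$ corresponds to $w$ or $w-W$ at $q$, and exactly one weight at $q$ is positive.
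\end{proof}

\begin{remark}
Propositions 2.1 and 2.2 do not by themselves bound the number of fixed points. For example, they hold with $N=4$ for the disjoint union of a suitable linear $\CP^3$ and any number of copies of the almost complex $S^6$. This is why we use holomorphic curves below.
\end{remark}

\section{Manifolds of index $n+1$}

Suppose that $N=n+1$. Then $X$ is weakly monotone, so the following form of Floer theory applies \cite{HS,PSS}, \cite[Ch.~12]{MS}.

Let $\Lambda$ be the rational Novikov ring of $\pi_2(X)/(\ker\omega\cap\ker c_1)$, with $\deg e^A=-2c_1\cdot A$. Its degree zero part $\Lambda_0$ is a field. The Floer homology of a nondegenerate Hamiltonian is isomorphic to $H_*(X)\otimes\Lambda$. Under this isomorphism, quantum multiplication by $h$ is given by counting Floer trajectories $\phi$ with $\phi(0,0)$ on a generic cycle dual to $h$.

We apply this to multiples of the moment map, as is done in \cite{RZ} for noncompact manifolds.

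\begin{lemma}
If $N=n+1$, then the action has exactly $n+1$ fixed points.
\end{lemma}

\begin{proof}
Let $Y$ be the sphere of Proposition 3.1. Consider $\CP^n$ with the linear action of weights $(0,w_1,\ldots,w_{n-1},W)$, scaled so that lines have area $\omega(Y)$. An equivariant complex vector bundle over a rotating sphere is determined by its weights at the poles. By the equivariant symplectic neighbourhood theorem, we can therefore identify a neighbourhood of $Y$ with a neighbourhood of the line $[z_0:0:\ldots:0:z_n]$.

Inside it choose a closed invariant tubular neighbourhood $U$ of $Y$ whose boundary misses $X^{\Z_W}$. Choose a compatible almost complex structure $J$ on $X$ that is the standard one near $U$.

Let $t<1/W$ be positive and irrational. The one-periodic orbits of $tH$ are the fixed points, and they are nondegenerate. The generator $pe^A$ of the Floer complex has
$$
\mbox{degree }\ -2\ell_p(t)-2c_1\cdot A\qquad\mbox{and action }\ tH(p)-\omega(A).
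$$
All degrees are even, so the differential vanishes. The generators $\pmin$ and $\pmax e^{[Y]}$ have degrees $0$ and $-2$. By $(2.1)$ their actions are $0$ and $-\varepsilon$, where
$$\varepsilon=(1-tW)\,\omega(Y).$$
We count the trajectories from the first generator to the second. They are solutions of
$$
\partial_s\phi+J\partial_\theta\phi+t\nabla H(\phi)=0,\qquad (s,\theta)\in{\mathbb R}\times{\bf S}^1, \eqno (4.1)
$$
and have energy $\varepsilon$.

\medskip

\noindent (a) {\it If $t$ is close to $1/W$, every trajectory of energy at most $\varepsilon$ that starts at $\pmin$ or $\pmax$ stays in $U$.}

Otherwise there are $t_i\to1/W$ and solutions $\phi_i$ whose energies tend to zero and which, after a shift in $s$, meet $\partial U$ at $s=0$. There is too little energy for a bubble. So a subsequence converges on compact sets to a solution of zero energy. This is a one-periodic orbit of $H/W$ that meets $\partial U$. But all such orbits lie in $X^{\Z_W}$, a contradiction.

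We fix such a $t$.

\medskip

\noindent (b) {\it The trajectories from $\pmin$ to $\pmax e^{[Y]}$ are regular, and $\phi\mapsto\phi(0,0)$ maps their space diffeomorphically onto $Y\setminus\{\pmin,\pmax\}$.}

By (a) we may work in $\CP^n$, where the gradient flow $g_s$ of $H$ is holomorphic. Equation $(4.1)$ says that $v=g_{ts}(\phi)$ is a holomorphic function of $\zeta=e^{2\pi(s+i\theta)}$. In an affine coordinate of weight $w$ at $\pmin$ or $\pmax$, this substitution is
$$v=|\zeta|^{tw}\phi.$$
We have $0<tw<1$ at $\pmin$ and $-1<tw<0$ at $\pmax$. Hence $\phi$ has the required limits if and only if $v$ extends to a rational curve with $v(0)=\pmin$ and $v(\infty)=\pmax$. Its area is $\omega(Y)$, so
$$v(\zeta)=[1:0:\ldots:0:c\zeta],\qquad c\in\C^*.$$
The same substitution identifies the kernel of the linearized equation with the holomorphic sections of $v^*T\CP^n=\cO(2)\oplus\cO(1)^{n-1}$ that vanish at $0$ and $\infty$. This space has real dimension two, which is the Fredholm index. So the trajectories are regular.

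\medskip

These trajectories cannot break. Indeed, by (a) an intermediate generator would be $\pmin e^{j[Y]}$ or $\pmax e^{j[Y]}$, and none of these has action in $(-\varepsilon,0)$. Nor can they bubble. So their count survives a small generic perturbation of the Floer data. By (b), the coefficient of $\pmax e^{[Y]}$ in the product of $h$ and $\pmin$ is $\pm h\cdot Y=\pm1$.

Thus quantum multiplication by $h$ is nonzero from degree $0$ to degree $-2$. Since $N=n+1$, these two parts of $H_*(X)\otimes\Lambda$ are $\Lambda_0[{\rm pt}]$ and $\Lambda_0[X]e^{[Y]}$. So $h*[{\rm pt}]$ is an invertible multiple of the unit $[X]$, and $h$ is invertible. Hence all the parts of even degree have the same dimension over $\Lambda_0$. For $0\le j\le n$ the part of degree $2j$ has dimension $b_{2j}$, and therefore $b_{2j}=1$.
\end{proof}

\begin{theorem}
Let $X$ be a closed connected symplectic $2n$-manifold with a Hamiltonian circle action whose fixed points are isolated. If $c_1(X)=(n+1)h$ with $h\in H^2(X;\Z)$, then $X$ is homotopy equivalent to $\CP^n$, and
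$$
H^*(X;\Z)=\Z[h]/(h^{n+1}),\qquad c(X)=(1+h)^{n+1}.
$$
The action has $n+1$ fixed points, and its weights are those of a linear action on $\CP^n$.
\end{theorem}

\begin{proof}
By Proposition 3.1 and Lemma 4.1, $N=n+1$ and all $b_{2j}=1$. Since $\int h^n=1$, each $h^j$ generates $H^{2j}(X;\Z)$. The classifying map of $h$ can be deformed into $\CP^n\subset\CP^\infty$. It is then a homology equivalence of simply connected spaces, hence a homotopy equivalence.

By Proposition 2.1, every polynomial $g$ of degree at most $n$ with coefficients in $\Z[z^{\pm1}]$ satisfies
$$
\sum_p\frac{g(z^{-a_p})}{\prod_j(1-z^{w_{pj}})}=g(0).
$$
Fix $p$ and take $g(\xi)=\prod_{p'\ne p}(1-z^{a_{p'}}\xi)$. We obtain
$$
\prod_j(1-z^{w_{pj}})=\prod_{p'\ne p}(1-z^{a_{p'}-a_p}).
$$
So the $a_p$ are distinct. Compare the orders of vanishing at a primitive $k$th root of unity. We find that $k$ divides as many weights at $p$ as differences $a_{p'}-a_p$ with $p'\ne p$.

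It remains to find the signs. Since $b_2=1$, we have $H(p)=\omega(Y)a_p$. Apply (M3) on the component of $X^{\Z_k}$ through $p$ to the class $\prod(h+a_{p'}u)$, where $p'$ runs over the fixed points of this component below $p$. It shows that $k$ divides at most as many negative weights at $p$ as negative differences $a_{p'}-a_p$. The reversed action gives the same bound for the positive ones. The totals agree, so both bounds are equalities for every $k$. Hence the weights at $p$ are the numbers $a_{p'}-a_p$, $p'\ne p$.

By (M2), the equivariant Chern class is $\prod_p(1+h+a_pu)$. Setting $u=0$ gives $c(X)=(1+h)^{n+1}$.
\end{proof}

The elliptic genus of level $n+1$ vanishes on $\CP^n$ \cite{Hir}. So the hypothesis of \cite{BCSS} always holds.

\begin{cor}
If $N=n+1$, then $X$ is complex cobordant to $\CP^n$, and its elliptic genus of level $n+1$ is zero.
\end{cor}

\section{Manifolds of index $n$}

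In this section $N=n\ge3$ and $[\omega]=h$. We keep the notation $W,Y,q,\kappa$ of Proposition 3.2. Since $\kappa$ is the only positive weight at $q$, exactly one invariant sphere $B$ has lower end $q$. Its weight is $\kappa$, and we call its upper end $q'$. A {\it line} is a holomorphic sphere of area one. Lines are simple and cannot break.

We use genus zero Gromov--Witten invariants $\langle\ldots\rangle_A$, with the divisor axiom and the associativity (WDVV) equations \cite{MS,Hi}. We also use their equivariant version and its localization formula \cite{Hi}, in the following case.

Let $\omega(A)=1$. The equivariant two-point invariant $I_A$ is a symmetric $\Q[u]$-bilinear form of degree $-2(2n-1)$, and it reduces to the ordinary invariant at $u=0$. We denote a fixed point and its equivariant Poincar\'e dual by the same letter. For $p\ne p'$ the localization formula gives the following.

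\begin{itemize}
\item[(L1)] If no invariant line of class $A$ joins $p$ and $p'$, then $I_A(p,p')=0$.
\item[(L2)] Suppose that there is exactly one such line. Consider the linearized Cauchy--Riemann operator on the vector fields along it that vanish at both poles, modulo reparametrizations. If its kernel and cokernel have no zero weights, then $I_A(p,p')=\pm e({\rm coker})/e(\ker)\ne0$, where $e$ is the equivariant Euler class.
\end{itemize}

Let $P\in H^{2n}(X;\Z)$ be the class of a point. For $\omega(A)=1$, define $D_A\in H^2(X;\Z)$ by
$$
\int D_A\,\beta=\langle P,\beta\rangle_A\quad\mbox{ for } \beta\in H^{2n-2}(X;\Z).
$$

\begin{lemma}
We have $D_{[Y]}\cdot B=\pm1$, and $D_A\cdot B=0$ for $A\ne[Y]$. If $B$ is a line and $q'=\pmax$, then $D_{[B]}\ne0$.
\end{lemma}

\begin{proof}
By $(2.1)$, an invariant line from $\pmin$ to $p$ has weight $a_p$. So $a_p\le W$, with equality only for the line $Y$. By (L1),
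$$
I_A(\pmin,q')=I_A(\pmin,\pmax)=0\quad\mbox{for all } A,
$$
and $I_A(\pmin,q)=0$ for $A\ne[Y]$.

The group $\Z_W$ has no nonzero fixed vectors in the normal bundle of $Y$, so (L2) applies to $Y$. By Proposition 3.2 this bundle is $\cO\oplus\cO(1)^{n-2}$, and the first summand has weight $\kappa$. Vanishing at the poles turns it into $\cO(-2)\oplus\cO(-1)^{n-2}$, whose index is minus the character of weight $\kappa$. Thus $I_{[Y]}(\pmin,q)=\pm\kappa u$. In equivariant cohomology $q-q'=\pm\kappa u[B]$, and the first statement follows.

Now let $B$ be a line with $q'=\pmax$. It is the only invariant line joining $q$ and $\pmax$. The weight zero part of its linearized operator is the linearized gradient equation in $X^{\Z_\kappa}$. The gradient lines ending at $\pmax$ fill an open set, so this part is surjective. Those starting at $q$ fill a two-dimensional disc, so its kernel consists of reparametrizations. By (L2), $I_{[B]}(q,\pmax)\ne0$. Write $q-\pmin=u\beta$. Then $I_{[B]}(\beta,\pmax)$ is a nonzero number, and so $D_{[B]}\ne0$.
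\end{proof}

Let $R$ be $H^*(X;\C)$ with the quantum product in which all $e^A$ are set equal to $1$. It is a commutative $\Z_n$-graded algebra, with $R^0=\C\oplus\C P$ and $R^j=H^{2j}$ for $0<j<n$. The form $\int\alpha*\beta=\int\alpha\beta$ pairs $R^j$ perfectly with $R^{-j}$. By Lemma 5.1,
$$
h*P=\sum_A D_A\ne0. \eqno (5.1)
$$
Since $\int P*P=0$, the product $P*P$ is a scalar. We write it as $c^2$.

\begin{lemma}
If $c=0$, then $h$ is invertible in $R$. If $c\ne0$, then $R=R_+\oplus R_-$, where $R_\pm$ has unit $e_\pm=(1\pm P/c)/2$, and every nonzero homogeneous element of $R_\pm$ is invertible in $R_\pm$.
\end{lemma}

\begin{proof}
By $(5.1)$ there is $\beta\in R^{-1}$ with $\int h*\beta*P\ne0$. So $h*\beta=c'+c''P$ with $c'\ne0$. If $c=0$, this element is invertible.

If $c\ne0$, then $e_\pm$ are complementary idempotents and $R_\pm^0=\C e_\pm$. For a nonzero $\alpha\in R_\pm^j$, choose $\beta\in R^{-j}$ with $\int\alpha*\beta\ne0$. Then $\alpha*\beta$ is a nonzero multiple of $e_\pm$.
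\end{proof}

\begin{lemma}
We have $b_2=1$.
\end{lemma}

\begin{proof}
Suppose that $b_2\ge2$. We find the cohomology ring, then the order of the fixed points, and then a second family of lines.

\medskip

\noindent (a) Let $D\in H^2$, and keep the variables $e^A$ for the moment. For degree reasons, $D*$ is the cup product on $H^{2j}$ with $j\le n-2$. For $\beta\in H^{2n-2}$ the divisor axiom gives
$$
D*\beta=\Bigl(\int D\beta\Bigr)P+\sum_A(D\cdot A)\Bigl(\int D_A\beta\Bigr)e^A,\qquad
D*P=\sum_A(D\cdot A)D_A\,e^A.
$$
Assume that $D_A\ne0$ and $D\cdot A=0$. Compare the coefficients of $e^A$ in $D*(h*\beta)=h*(D*\beta)$, and in the same identity for $\gamma\in H^{2n-4}$. We get
$$
\Bigl(\int D_A\beta\Bigr)D=\Bigl(\int D\beta\Bigr)D_A,\qquad \int D_AD\gamma=0.
$$
So $D$ is a multiple of $D_A$, and $DD_A=0$. Therefore $b_2=2$, and
$$
D_A\ne0\quad\mbox{implies}\quad D_A\cdot A=0\ \mbox{ and }\ D_A^2=0. \eqno (5.2)
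$$

Put $f=\pm D_{[Y]}$, with the sign chosen so that $f\cdot B=1$. Then $f\cdot Y=0$ and $f*f=f^2=0$. By Lemma 5.2, $c=0$ and $h$ is invertible in $R$. Hence $h^j$ and $fh^{j-1}$ form a basis of $H^{2j}(X;\Q)$ for $0<j<n$, and there are $2n$ fixed points. By Poincar\'e duality, $\nu:=\int fh^{n-1}$ is a nonzero integer.

\medskip

\noindent (b) Since $f^2=0$, by (M2) the function $f(p)^2$ is a linear combination of $1$, $a_p$ and $f(p)$. By $(2.1)$ we have $f(\pmin)=f(q)=0$ and $f(q')=\kappa$. Evaluating at these three points gives $f(p)^2=\kappa f(p)$. So the fixed points split into the sets $Z_0$, where $f=0$, and $Z_1$, where $f=\kappa$.

On each of these sets $a_p$ takes at least $n$ values. Otherwise $f$ or $f+\kappa u$, multiplied by $n-1$ factors of the form $h+au$, would vanish at all fixed points, and we would have $\nu=0$. So each set has $n$ points. Denote the values of $a_p$ by
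$$
\alpha_0<\ldots<\alpha_{n-1}\ \mbox{ on } Z_0,\qquad \beta_0<\ldots<\beta_{n-1}\ \mbox{ on } Z_1.
$$
The classes $h$ and $f$ generate the rational cohomology. Therefore an equivariant class of degree $2i$ restricts to $g_0(a_p)(-u)^i$ on $Z_0$ and to $g_1(a_p)(-u)^i$ on $Z_1$, where $g_0,g_1$ are polynomials of degree at most $i$ with the same coefficient of $a^i$. Every such pair occurs. The pair $\prod_j(a-\alpha_j)$, $\prod_j(a-\beta_j)$ gives the zero class. Setting $u=0$ in this relation and using Proposition 2.1, we get
$$
2=\int h^n=\frac{\nu}{\kappa}\sum_j(\beta_j-\alpha_j). \eqno (5.3)
$$

Let $p_i\in Z_0$ be the point with value $\alpha_i$. Apply (M3) to the class $(f+\kappa u)\prod_{j<i}(h+\alpha_ju)$, and for the reversed action to the product over $j>i$. We get $i\le\lambda_{p_i}\le i+1$. The product over all $j\ne i$ vanishes at every fixed point except $p_i$ and has integral $\nu$. By localization,
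$$
\nu\prod_j w_{p_ij}=\kappa\prod_{j\ne i}(\alpha_j-\alpha_i).
$$
At $p_0=\pmin$ this gives $\nu>0$. Comparing signs at $p_i$ then gives $\lambda_{p_i}=i$. In particular, $q=p_{n-1}$.

We claim that $\beta_i>\alpha_i$ for all $i$. Take the class of degree $2i$ that (M3) provides for $p_i$. If $\beta_i\le\alpha_i$, then its polynomial $g_1$ has $i+1$ roots, so $g_1=0$. Then $g_0$ has degree less than $i$ and has $i$ roots, so $g_0=0$. But the class is nonzero at $p_i$. This proves the claim.

\medskip

\noindent (c) By $(5.3)$, the positive numbers $\beta_i-\alpha_i$ have sum at most $2\kappa$. By $(2.1)$, for some $j$ we have
$$a_{q'}=\beta_j=\alpha_{n-1}+\kappa\,\omega(B).$$
If $j<n-1$, then both $\beta_j-\alpha_j$ and $\beta_{n-1}-\alpha_{n-1}$ exceed $\kappa$, which is impossible. So $j=n-1$ and $q'=\pmax$. Also $\kappa\,\omega(B)<2\kappa$, so $B$ is a line.

By Lemma 5.1, $D_{[B]}\ne0$. By $(5.2)$, $D_{[B]}\cdot B=0$, whereas $f\cdot B=1$. Thus $f$ and $D_{[B]}$ form a basis of $H^2(X;\Q)$, and both have square zero. Then $h^3=0$. This is impossible, because $h=[\omega]$ and $n\ge3$.
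\end{proof}

For the last step we use the theorems of Hattori and Li \cite{Hat,Li1,Li2}: {\it if $[\omega]=h$ is primitive, $c_1=nh$, $n\ge3$, and the action has $n+1$ or $n+2$ fixed points, then the integral cohomology ring, the Chern classes and the weights are those of $Q_n$ with a linear action.}

\begin{theorem}
Let $X$ be a closed connected monotone symplectic $2n$-manifold, $n\ge3$, with a Hamiltonian circle action whose fixed points are isolated. If $X$ has index $n$, then it has the integral cohomology ring and the Chern classes of the quadric $Q_n$. The weights of the action are those of a linear action on $Q_n$.
\end{theorem}

\begin{proof}
Rescale $\omega$ so that $[\omega]=h$. It is enough to show that there are at most $n+2$ fixed points.

By Lemma 5.3 and $(5.1)$, $h*P$ is a nonzero multiple of $h$. Since $h*P*P=c^2h$, we have $c\ne0$, and we can choose its sign so that $h*P=ch$. Then $h\in R_+$. By Lemma 5.2, each $R_+^j$ has dimension one. Also, for some divisor $d$ of $n$, the space $R_-^j$ has dimension one if $d\mid j$ and is zero otherwise. So the number of fixed points is $n+n/d$.

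Suppose that $n/d\ge3$. Choose nonzero elements
$$
\eta\in R_-^d\subset H^{2d},\qquad \eta'\in R_-^{n-2d}\subset H^{2n-4d}.
$$
Then $\eta''=\eta*\eta'$ spans $R_-^{n-d}$, so $\int\eta\eta''\ne0$. Write $\langle\ldots\rangle$ for the sum of the invariants over all classes $A$. The WDVV equation with the additional insertion $\eta$ says that
$$
\langle\gamma_1,\gamma_2,\eta,\gamma_3*\gamma_4\rangle+\langle\gamma_1*\gamma_2,\eta,\gamma_3,\gamma_4\rangle
$$
is symmetric in $\gamma_1,\ldots,\gamma_4$. Apply it to $(h,\eta,\eta',e_-)$ and $(h,e_-,\eta,\eta')$. Since $h*R_-=0$, we get
$$
\langle h,\eta,\eta,\eta'\rangle=\langle h,e_-,\eta,\eta''\rangle.
$$

By the divisor axiom, the left side is $\sum_A\omega(A)\langle\eta,\eta,\eta'\rangle_A$. The three degrees add up to $2n$, so only $A=0$ can contribute, and the sum is zero. On the right side only the term $-P/(2c)$ of $e_-$ and the classes of area one contribute. Since $P*\eta=-c\eta$, the right side equals
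$$
-\frac1{2c}\int(P*\eta)\,\eta''=\frac12\int\eta\eta''\ne0.
$$
This contradiction shows that $n/d\le2$.
\end{proof}

\begin{remark}
Theorem 4.1 does not assume monotonicity, but Theorem 5.1 needs it. The bundle of lines in $\cO(-1)^2\oplus\cO^{n-2}$ over $\CP^1$ is a toric manifold of index $n$ with $2n$ fixed points.
\end{remark}

\begin{cor}
Let $X$ be monotone, with $N\ge n\ge3$. Then $X$ has the integral cohomology ring and the Chern classes of $\CP^n$ or of $Q_n$. In particular, $b_2(X)=1$, and $X$ is complex cobordant to one of these two Fano manifolds.
\end{cor}

\end{document}
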